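\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ai}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}

\title{The overlap of the continuum directed polymer\\ and free fermions at finite temperature}
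\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We compute the law of the replica overlap of the continuum directed
  random polymer at every finite time. Its Laplace transform is the
  average of an explicit functional of the GOE Airy point process. We
  obtain it from the joint law of the integral and the squared $L^2$
  norm of the fundamental solution of the stochastic heat equation. The
  proof has two parts. First, we introduce an observable of the
  stochastic six-vertex model which becomes free-fermionic once the
  heights are shifted by an independent discrete Gaussian variable.
  Second, we take the weakly asymmetric limit, in which only the edge
  of the Fermi sea contributes.
\end{abstract}

\section{Introduction} \label{sec:intro}

The continuum directed random polymer, constructed by Alberts, Khanin
and Quastel~\cite{AKQ}, is a Brownian path reweighted by a space-time
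white noise $\xi$. Its point-to-point partition function solves the
stochastic heat equation
\begin{equation} \label{eq:she}
  \partial_t Z=\tfrac12\partial_x^2 Z+\xi Z,\qquad Z(0,\cdot)=\delta_0,
\end{equation}
and $\ln Z$ is the narrow wedge solution of the KPZ equation. Given the
noise, the endpoint of the polymer has a density proportional to
$Z(t,\cdot)$. This density does not spread out as $t$ grows. The usual
order parameter for this localization is the \emph{replica overlap}
\begin{equation}
  \cO_t:=\frac{\int_\R Z(t,x)^2\,dx}{\left(\int_\R Z(t,x)\,dx\right)^2}.
\end{equation}
It is the density at $0$ of the difference between the endpoints of two
polymers drawn independently in the same environment.

The overlap has mostly been studied at large times. For lattice
polymers, Carmona and Hu~\cite{CH} and Comets, Shiga and
Yoshida~\cite{CSY} related its time average to the free energy, and
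Bates and Chatterjee~\cite{BC} described time averages of the whole
endpoint law. Limits without time averaging were found by Comets and
Nguyen~\cite{CN} for the stationary log-gamma polymer, and by Das and
Zhu~\cite{DZ} for the continuum polymer. At finite time, the moments of
the endpoint density obey a hierarchy of equations which does not
close~\cite{GH}. There are exact formulas for $Z(t,x)$ at one
point~\cite{ACQ,BG16}. The integral $\int Z$ was treated by Calabrese
and Le Doussal~\cite{CLD} with the nonrigorous replica method (see
also~\cite{OQR}), and the log-gamma analogue of $\int Z^2$ by Bisi,
O'Connell and Zygouras~\cite{BOZ}. The overlap, however, depends on the
joint law of these two strongly correlated integrals. To our knowledge
no formula for its distribution, even a conjectural one, has been
given.

In this paper we determine this distribution. Let $\ai_1>\ai_2>\cdots$
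be the \emph{GOE Airy point process}, that is the limit in law of the
numbers $n^{1/6}(\lambda_j-2\sqrt n)$ when $\lambda_1>\cdots>\lambda_n$
have density proportional to
$\prod_{i<j}(\lambda_i-\lambda_j)\prod_i e^{-\lambda_i^2/4}$. For
$t,\alpha>0$ we set
\begin{equation} \label{eq:theta}
  r_j:=e^{t^{1/3}\ai_j/2},\qquad \theta_j=\theta_j(\alpha):=\arsinh(\alpha r_j).
\end{equation}
Both sequences are almost surely summable. Our main result is the
following.

\begin{thm} \label{thm:overlap}
  Let $t,\beta>0$. Almost surely there is a unique $\alpha>0$ such that
  $\sum_{j\geq1}(-1)^{j-1}\theta_j(\alpha)=\beta$. With this random
  value of $\alpha$ we have
  \begin{equation} \label{eq:overlap}
    \E\, e^{-2\beta^2\cO_t}=\E\left[\frac{\beta}{\sum_{j\geq1}(-1)^{j-1}\tanh\theta_j}\,
      \prod_{j\geq1}\frac1{\cosh\theta_j}\right].
  \end{equation}
\end{thm}

We deduce it from a formula for the joint Laplace transform of
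\[
  \cM_t:=e^{t/24}\int_\R Z(t,x)\,dx,\qquad \cQ_t:=e^{t/12}\int_\R Z(t,x)^2\,dx .
\]

\begin{thm} \label{thm:joint}
  For all $t,\alpha>0$ and $\mu\geq0$ we have
  \begin{equation} \label{eq:joint}
    \E\exp\left(-\frac{\mu\alpha}2\cM_t-\frac{\alpha^2}2\cQ_t\right)
    =\E\prod_{j\geq1}\frac{e^{(-1)^j\mu\theta_j(\alpha)}}{\cosh\theta_j(\alpha)} .
  \end{equation}
\end{thm}

The number $t^{1/3}$ acts as an inverse temperature: the factor
$1/\cosh\theta_j=(1+\alpha^2e^{t^{1/3}\ai_j})^{-1/2}$ is the square root
of a Fermi factor. At short times many points of the Airy process
contribute. At large times only $\ai_1$ does, and its position drops
out of~\eqref{eq:overlap}.

\begin{cor} \label{cor:limit}
  As $t\to\infty$ we have $\E\,e^{-2\beta^2\cO_t}\to\beta/\sinh\beta$.
  Equivalently, $\cO_t$ converges in law to
  $\sum_{n\geq1}E_n/(2\pi^2n^2)$, where the $E_n$ are independent
  exponential variables of mean $1$.
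\end{cor}

We include the corollary mainly as a check. By Lamperti's time change,
this law is the one expected for a locally Brownian free energy profile
such as that of~\cite{DZ}. Its mean $1/12$ agrees with It\^o's formula
$\frac{d}{dt}\E\ln\int Z=-\frac12\E\cO_t$ and the free energy $-1/24$.
Similarly, the case $\mu=0$ of~\eqref{eq:joint} has the form of the
half-space formula of~\cite{BBCW}, as~\cite{BOZ} would suggest.

Our starting point is the work of Betea and Bouttier~\cite{BB} on the
periodic Schur process. They explained Borodin's
shift-mixing~\cite{Bor07} as a passage to the grand canonical ensemble:
a system which is not free at fixed charge obeys Wick's lemma once the
charge is given a discrete Gaussian law. We apply this idea to an
interacting model. We weight the height profile of the stochastic
six-vertex model by a soft wall, which discretizes the exponential
in~\eqref{eq:joint}, and we give the position of the wall the law of
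the fermionic charge. The resulting expectation equals an average over
a Pfaffian Schur measure (Theorem~\ref{thm:discrete}). The quantity
averaged is a product of $2\times2$ matrices, which replace the scalar
Fermi factors.

Several other ideas are borrowed. Matching six-vertex observables with
Schur measures goes back to Borodin~\cite{Bor18}; it was done in a
half-space in~\cite{BBCW}, and the link between KPZ models and periodic
or free boundary Schur measures was developed in~\cite{IMS}. We prove
our identity by the Izergin--Korepin method with a reflecting boundary,
as in~\cite{Kup,BWZ}. The shape of the wall is suggested by the
relation between polymers and the Toda chain~\cite{OC}, which stays
integrable in a boundary potential $ue^{X}+ve^{2X}$~\cite{Skl,vDE}.
Boundary states of indefinite charge are taken from~\cite{BBNV}, and
the description of a point process by parities from~\cite{TZ}.

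\paragraph{Outline.} Section~\ref{sec:warm} shows the effect of
shift-mixing in the simplest case. Section~\ref{sec:model} states the
exact identity for the six-vertex model, and
Section~\ref{sec:fermions} proves it. In Section~\ref{sec:edge} we
reduce our results to three limit statements and prove the two which
concern the Schur measure. The third one is proved in
Section~\ref{sec:asep}, and Section~\ref{sec:conclusion} contains some
final remarks. The reflection equation is checked in
Appendix~\ref{sec:refl}, and a computation for real Wishart matrices is
done in Appendix~\ref{sec:wishart}.

\section{Warm-up: shift-mixing and a three-term recurrence} \label{sec:warm}

Fix $q\in(0,1)$, $b\in(0,1]$ and $\zeta>0$. For $k,H\in\Z$ and
$m\in2\Z$ we put
\[
  a_k:=\zeta q^k,\qquad \varpi(H):=\zeta^Hq^{H(H-1)/2},\qquad
  \delta(y):=(1-y)(1+by),\qquad \Phi(m):=\prod_{j\geq1}\delta(q^{m+2j}).
\]
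We think of $\Phi(m)$ as the weight of a path which descends from
$+\infty$ to height $m$ above a wall. It lies in $[0,1]$, vanishes for
$m<0$, and tends to $1$ as $m\to\infty$. The weight $\varpi(H)$ is that
of the charge $H$ in the grand canonical ensemble
of~\cite[Section~2]{BB}. By the Jacobi triple product identity,
\begin{equation} \label{eq:Theta}
  \Theta:=\sum_{H\in2\Z}\varpi(H)
  =(q^4;q^4)_\infty\prod_{j\geq0}(1+\zeta^2q^{4j+1})(1+\zeta^{-2}q^{4j+3}),
\end{equation}
where $(u;u)_\infty=\prod_{n\geq1}(1-u^n)$. Placing the wall at height
$H$ and summing over $H$, we define
\[
  f(k):=\sum_{H\equiv k\ (2)}\varpi(H)\Phi(k-H),\qquad
  v_k:=\begin{pmatrix}f(k)\\ f(k+1)-a_kf(k)\end{pmatrix}.
\]
We also need the matrices
\[
  V_+(a):=\begin{pmatrix}a&1\\1&-qba\end{pmatrix},\qquad
  V_-(a):=\begin{pmatrix}ba&1\\1&-qa\end{pmatrix}.
\]

\begin{lem} \label{lem:f}
  We have
  \begin{equation} \label{eq:rec}
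    f(k+1)=(1-b)a_kf(k)+(1+ba_k^2/q)f(k-1),
  \end{equation}
  or equivalently $v_{k+1}=V_+(a_k)v_k$. Moreover
  $f(k+1)f(k-1)\geq qf(k)^2$ and, displaying the dependence on $\zeta$,
  $v_1(\zeta)=\zeta v_0(q\zeta)$.
\end{lem}

\begin{proof}
  With $y=q^{k+1-H}$ we have
  $\Phi(k-1-H)=(1-(1-b)y-by^2)\Phi(k+1-H)$. The Gaussian weight turns
  multiplication by $y$ into a shift: $y\varpi(H)=a_k\varpi(H-1)$ and
  $y^2\varpi(H)=q^{-1}a_k^2\varpi(H-2)$. Summing over $H$
  gives~\eqref{eq:rec}. Next,
  $f(k)/\varpi(k)=\sum_{m\in2\Z}\Phi(m)\zeta^{-m}q^{m(m+1)/2}q^{-km}$ is
  log-convex in $k$, and $\varpi(k+1)\varpi(k-1)=q\varpi(k)^2$. The
  last claim follows from
  \begin{equation} \label{eq:shift}
    \varpi(H+1;\zeta)=\zeta\,\varpi(H;q\zeta). \qedhere
  \end{equation}
\end{proof}

Thus the shift-mixed weight is computed by a product of matrices, one
for each site of a completely filled Fermi sea. We will see that making
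the path random amounts to putting random holes in this sea.

\section{A shift-mixed observable of the six-vertex model} \label{sec:model}

\paragraph{The dynamics.} A \emph{path} is an integer-valued function
$h$ on an interval of $\Z$ with steps $\pm1$, written $\up$ and $\dn$.
If $h$ has a local extremum at an interior site $j$, we write $h^j$ for
the path in which this extremum is flipped. We define operators on
functions of paths by
\[
  L_jF(h):=\begin{cases}
    F(h^j)-F(h)&\text{if $j$ is a local minimum},\\
    q^2\left(F(h^j)-F(h)\right)&\text{if $j$ is a local maximum},\\
    0&\text{otherwise},\end{cases}
  \qquad P_j(z):=1+p(z)L_j,\quad p(z):=\frac{1-z}{1-q^2z}.
\]
For $z\in[0,1]$, $P_j(z)$ is a Markov operator, which we call a
\emph{gate}. It is one vertex of the stochastic six-vertex model.

Let $x_1,\ldots,x_N\in[0,1)$. We start from the wedge $j\mapsto|j-N|$
on $\{0,\ldots,2N\}$. For each pair $i<j$ we apply the gate
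$P_{i+j-1}(x_ix_j)$, called gate $(i,j)$, in decreasing order of $j-i$.
Gates with the same value of $j-i$ commute. Let $h$ be the resulting
random path.

\paragraph{The observable.} To a two-step path starting at height $m$
we give the following weight $w_x$, where $y=q^m$:
\begin{equation} \label{eq:w}
  \dn\dn:\ \delta(y),\qquad \up\up:\ 1,\qquad
  \dn\up:\ 1-\frac{qx}{1+qx}(1-b)y,\qquad \up\dn:\ 1-\frac{q^2}{1+qx}(1-b)y .
\end{equation}
We cut $h$ into $N$ \emph{cells} of two steps and consider the
shift-mixed expectation
\begin{equation} \label{eq:G}
  G_N(x;\zeta):=\sum_{H\equiv N\ (2)}\varpi(H)\,\Phi(N-H)\;
  \E\prod_{i=1}^Nw_{x_i}\left((h-H)|_{[2i-2,2i]}\right).
\end{equation}

\paragraph{The Schur measure.} A \emph{configuration} is a finite set
$A\subset\Z_{\geq0}$. Its elements are \emph{particles}, and the other
elements of $\Z_{\geq0}$ are \emph{holes}. If $A=\{k_1>\cdots>k_N\}$,
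we write $D_A(x):=\det(x_i^{k_j})_{i,j=1}^N$ and associate with $A$ the
partition $\lambda_i=k_i-N+i$. Let $\col(A)$ be the number of holes
having an odd number of particles above them, and $\row(A)$ the number
of particles having an odd number of holes below them. These are the
numbers of odd columns and odd rows of $\lambda$. Littlewood's
identities~\cite[I.5, Examples~7 and~8]{Mac} read
\begin{equation} \label{eq:little}
  \sum_{|A|=N}c^{\col(A)}D_A(x)=\Delta(x)\prod_i\frac1{1-cx_i},\qquad
  \sum_{|A|=N}c^{\row(A)}D_A(x)=\Delta(x)\prod_i\frac{1+cx_i}{1-x_i^2},
\end{equation}
where $\Delta(x):=\prod_{i<j}\frac{x_i-x_j}{1-x_ix_j}$. For
$c\in(0,1]$, the \emph{Pfaffian Schur measure} $\Prob_c$ gives to an
$N$-particle configuration a probability proportional to
$c^{\col(A)}s_\lambda(x)$, see~\cite{BR,BBNV}. We write $\E_c$ for its
expectation.

The \emph{spin} at $k\geq0$ is
$\sigma_k:=(-1)^{\#\{\text{holes}<k\}}$. We attach to each site the
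matrix
\[
  V_k:=\begin{cases}
    V_{\sigma_k}(a_k)&\text{if $k$ is a particle},\\
    \diag(1,q)&\text{if $k$ is a hole with an even number of particles above it},\\
    \diag(q^{-1},1)&\text{if $k$ is a hole with an odd number of particles above it}.
  \end{cases}
\]
Let $W(A)$ be the first coordinate of $V_K\cdots V_1V_0\,v_0$. It does
not depend on $K\geq\max A$.

\begin{thm} \label{thm:discrete}
  For all $N\geq0$ and $x_1,\ldots,x_N\in[0,1)$ we have
  $G_N(x;\zeta)=\E_qW$.
\end{thm}

\section{Derivation via free fermions} \label{sec:fermions}

We show that both sides of Theorem~\ref{thm:discrete} are rational
functions $F_N(x;\zeta)$ of $x$ with the following properties.
\begin{itemize}
\item[(P1)] $\widehat F_N:=F_N\prod_i(1+qx_i)\prod_{i<j}(1-q^2x_ix_j)$
  is a symmetric polynomial of degree at most $N$ in each variable.
\item[(P2)] If $N\geq2$ and $x_1x_N=1$, then
  $F_N(x;\zeta)=F_{N-2}(x_2,\ldots,x_{N-1};\zeta)$.
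\item[(P3)] $F_N(0,x_2,\ldots,x_N;\zeta)=\zeta F_{N-1}(x_2,\ldots,x_N;q\zeta)$.
\item[(P4)] $\widehat F_N(-1/q,\ldots,-1/q)=(q-q^{-1})^{\binom N2}(1-b)^N\zeta^Nf(0)$.
\end{itemize}
These properties determine $F_N$. Indeed (P4) gives $F_0=f(0)$. If two
solutions agree up to rank $N-1$, the difference of their polynomials
$\widehat F_N$ is divisible by $\prod_ix_i\prod_{i<j}(1-x_ix_j)$. This
product has degree $N$ in each variable, so the quotient is a constant,
and this constant is zero by (P4).

\paragraph{The six-vertex side.} The degree bound in (P1) is clear
from~\eqref{eq:G}. The symmetry comes from two local relations. The
identities $L_j^2=-(1+q^2)L_j$ and $L_jL_{j\pm1}L_j=q^2L_j$ give the
Yang--Baxter equation
\begin{equation} \label{eq:ybe}
  P_j(z)P_{j+1}(zz')P_j(z')=P_{j+1}(z')P_j(zz')P_{j+1}(z).
\end{equation}
On four-step paths we have the reflection equation
\begin{equation} \label{eq:refl}
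  P_1(x'/x)P_2(xx')(w_x\otimes w_{x'})=P_3(x'/x)P_2(xx')(w_{x'}\otimes w_x),
\end{equation}
which is proved in Appendix~\ref{sec:refl}.

The expectation in~\eqref{eq:G} is obtained by applying the gates to
$\bigotimes_iw_{x_i}$, last gate first, and evaluating at the wedge.
Attach lines labelled $1/x_i$ and $x_i$ to the two steps of cell $i$.
Each gate crosses two adjacent lines, and its parameter is the left
label divided by the right one. Gate $(i,j)$ crosses $x_i$ with
$1/x_j$, and the lines reach the wedge in the order
$1/x_1,\ldots,1/x_N,x_1,\ldots,x_N$. Evaluation at the wedge is
unchanged by any $P_j$ with $j\neq N$, so we may insert there a
crossing of $1/x_i$ and $1/x_{i+1}$. By~\eqref{eq:ybe} it can be moved
through the lines $x_1,\ldots,x_{i-1}$. By~\eqref{eq:refl} it then
becomes a crossing of $x_{i+1}$ and $x_i$. We move the latter through
$1/x_{i+2},\ldots,1/x_N$ back to the wedge, where it disappears. This
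exchanges $x_i$ and $x_{i+1}$ and proves (P1).

For the next two properties, note that gate $(1,j)$ acts at site $j$,
whereas the earlier gates $(i',j')$ with $i'\geq2$ act at sites
$\geq j+3$. So the gates $(1,N),\ldots,(1,2)$ may be applied first. The
same holds for the gates $(i,N)$.

If $x_1x_N=1$, gate $(1,N)$ is the identity. The other gates $(1,j)$
and $(i,N)$ then meet no extremum, and the remaining ones form the
system of size $N-2$. The outer cells are $\dn\dn$ and $\up\up$, and
$\Phi(N-H)\delta(q^{N-H})=\Phi(N-2-H)$. This is (P2).

If $x_1=0$, each gate $(1,j)$ flips a local minimum with probability
$p(0)=1$. The first cell becomes $\dn\up$, of weight $1$, and the rest
of the path is the wedge of size $N-1$ raised by one unit.
By~\eqref{eq:shift} we get (P3).

Finally, clear the denominators and set all $x_i=-1/q$. Each gate
becomes $(1-q^{-2})L_j$, and the cells $\up\up$ and $\dn\dn$ get weight
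zero. So the final path must have height $N$ at all even sites. The
lowest such path has all its cells equal to $\dn\up$, and reaching it
takes $\binom N2$ upward flips. This is the total number of gates, so a
single history contributes. Each cell has weight $(1-b)q^{N-H}$, and
\[
  \sum_{H\equiv N\ (2)}\varpi(H)\Phi(N-H)q^{N(N-H)}=\zeta^Nq^{\binom N2}f(0)
\]
by the change of index $H\to H+N$. This is (P4).

\paragraph{The fermionic side.} We index coordinates by $0$ and $1$
and expand the matrix product defining $W(A)$. A term is given by a
decomposition $A=S\sqcup S'$, where $S'$ is the set of particles at
which an off-diagonal entry is used. At a site $k\notin S'$ the current
index $\tau$ is the parity of the number of elements of $S'$ above $k$.
The initial index is $e:=|S'|\bmod2$. A particle $k\in S$ contributes
$a_k(-q)^\tau$, times $b$ if $(-1)^\tau\sigma_k=-1$.

The signs multiply to the signature $\sgn(S,S')$ of the shuffle which
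puts the columns of $D_A$ indexed by $S$ first. The factors $q^\tau$
and those of the holes multiply to $q^{\col(S')-\col(A)}$. The number
of sites below $k\in S$ which are not in $S$ is even exactly when
$(-1)^{e+\tau}\sigma_k=1$. Therefore
\[
  q^{\col(A)}W(A)=\sum_{A=S\sqcup S'}v_0(e)\sgn(S,S')\,q^{\col(S')}\,b^{n_e(S)}\prod_{k\in S}\zeta q^k,
\]
where $n_0(S)=\row(S)$ and $n_1(S)=|S|-\row(S)$.

Multiply by $D_A(x)$ and use the Laplace expansion
$\sgn(S,S')D_A(x)=\sum_I\sgn(I)D_S(x_I)D_{S'}(x_{I^c})$. Its right-hand
side vanishes when $S$ and $S'$ intersect. We may thus sum over $S$ and
$S'$ independently, using one identity of~\eqref{eq:little} for each.
After normalization we get
\begin{equation} \label{eq:subset}
  \E_qW=\sum_{I\subset\{1,\ldots,N\}}v_0(e)\,\zeta^{|I|}q^{\binom{|I|}2}
  \prod_{i\in I}\rho_e(x_i)\prod_{\substack{i<j\\ i,j\in I}}p(x_ix_j)
  \prod_{\substack{i\in I\\ j\notin I}}\frac{1-x_ix_j}{x_i-x_j},
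\end{equation}
where $e=N-|I|\bmod2$, $\rho_0(x)=\frac{1+bqx}{1+qx}$ and
$\rho_1(x)=\frac{b+qx}{1+qx}$.

This rational function is symmetric, so its simple poles at $x_i=x_j$
cancel. It stays bounded as one variable tends to infinity. This gives
(P1). If $x_1x_N=1$, the terms in which $I$ contains $1$ or $N$ vanish.
In the other terms the factors with $j=1$ and $j=N$ cancel, which gives
(P2). If one variable is zero, site $0$ is almost surely a particle,
and the other particles, shifted by one, follow the measure with $N-1$
variables. So (P3) follows from
$V_+(a_0)v_0=v_1=\zeta v_0(q\zeta)$. For (P4) we take $x_j=-(1+ju)/q$
and let $u\to0$. The ratios $(1-q^2x_ix_j)/(x_i-x_j)$ stay bounded,
while each $j\notin I$ brings a factor $1+qx_j\to0$. Only
$I=\{1,\ldots,N\}$ survives, and it has the required value. This proves
Theorem~\ref{thm:discrete}. \qed

\begin{rem}
  The product $\Delta$ is a Pfaffian, by an identity of Schur. So for
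  even $N$ the sum~\eqref{eq:subset}, multiplied by $\Delta(x)$,
  consists of products of complementary Pfaffian minors of
  $\frac{x_i-x_j}{1-x_ix_j}$ and $\frac{qx_i-qx_j}{1-q^2x_ix_j}$
  (bordered when their size is odd). Within each parity class of $|I|$
  the coefficients are geometric in $|I|$. This is where shift-mixing
  is used, through (P4), and it is what allows $\zeta$ to be absorbed
  into one-site weights.
\end{rem}

\section{Edge behavior and proof of the main results} \label{sec:edge}

Fix $t,\alpha>0$ and $\mu\geq0$. We let $\eps\to0^+$ in the regime
\begin{equation} \label{eq:scaling}
  q=e^{-\eps},\qquad b=1-\mu\eps,\qquad T=t\eps^{-3},\qquad \zeta=\alpha q^{-T/2},\qquad
  x_1=\cdots=x_N=1-T/N,
\end{equation}
with $N$ even. Constants may depend on $t,\alpha,\mu$ but not on $\eps$
or $N$.

\begin{prop} \label{prop:asep}
  In the regime~\eqref{eq:scaling},
  $\lim_{\eps\to0}\lim_{N\to\infty}G_N/\Theta$ exists and equals the
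  left-hand side of~\eqref{eq:joint}.
\end{prop}

For fixed $\eps$ and $N\to\infty$ we have
\[
  g(z):=\prod_{i=1}^N\frac{x_i+z}{1+x_iz}\longrightarrow
  g_T(z):=\exp\left(-T\,\frac{1-z}{1+z}\right)
\]
locally uniformly in the unit disk. In the rest of this section we
choose $N=N(\eps)$ so large that $G_N/\Theta$ is within $\eps$ of its
limit, and that $|g/g_T-1|\leq\eps$ for $|z|\leq1-1/T$. We denote the
holes by $y_1<y_2<\cdots$ and set $r_j^\eps:=q^{y_j-T/2}$, so that
$a_{y_j}=\alpha r_j^\eps$.

\begin{prop} \label{prop:holes}
  Under $\Prob_q$, the sequence $(r_j^\eps)_{j\geq1}$ converges in law
  in $\ell^2$ to the sequence $(r_j)_{j\geq1}$ of~\eqref{eq:theta}.
\end{prop}

\begin{prop} \label{prop:W}
  For small $\eps$ we have $|W(A)|\leq C\Theta$ for all $N$-particle
  configurations $A$. Suppose moreover that along a sequence of
  configurations $(r_j^\eps)$ converges in $\ell^2$ to a strictly
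  decreasing positive sequence $(r_j)$. Then
  \[
    \frac{W(A)}\Theta\to\prod_{j\geq1}\frac{e^{(-1)^j\mu\arsinh(\alpha r_j)}}{\sqrt{1+\alpha^2r_j^2}} .
  \]
\end{prop}

\paragraph{Proof that these propositions imply Theorem~\ref{thm:joint}.}
Divide the identity of Theorem~\ref{thm:discrete} by $\Theta$. Its
left-hand side converges to that of~\eqref{eq:joint} by
Proposition~\ref{prop:asep}. Its right-hand side converges to that
of~\eqref{eq:joint} by Propositions~\ref{prop:holes} and~\ref{prop:W},
Skorokhod's representation theorem and bounded convergence. \qed

\paragraph{Proof that Theorem~\ref{thm:joint} implies
  Theorem~\ref{thm:overlap} and Corollary~\ref{cor:limit}.}
Let $B(\alpha):=\sum_j(-1)^{j-1}\theta_j$ and
$\Pi(\alpha):=\prod_j1/\cosh\theta_j$. We have $B(0^+)=0$ and
$\alpha B'(\alpha)=\sum_j(-1)^{j-1}\tanh\theta_j>0$. By monotone
convergence $B(\infty)=\frac12t^{1/3}\Sigma$, where
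$\Sigma:=\sum_j(\ai_{2j-1}-\ai_{2j})$.

We claim that $\Sigma=\infty$ almost surely. Letting $\alpha\to0$
in~\eqref{eq:joint} with $\mu\alpha$ fixed shows that
$2\sum_j(-1)^{j-1}r_j$ has the law of $\cM_t$. It therefore tends to
$1$ in probability as $t\to0$. But it is at most $t^{1/3}r_1\Sigma$,
which tends to $0$ on the event $\Sigma<\infty$. This proves the claim,
so $B$ is a bijection of $(0,\infty)$.

Differentiate~\eqref{eq:joint} with respect to $\mu>0$ and integrate
against $d\alpha/\alpha$. Change variables to $\beta=\alpha\cM_t/2$ on
the left and to $\beta=B(\alpha)$ on the right. Since
$\cO_t=\cQ_t/\cM_t^2$, Tonelli's theorem gives
\[
  \int_0^\infty e^{-\mu\beta}\,\E\,e^{-2\beta^2\cO_t}\,d\beta
  =\int_0^\infty e^{-\mu\beta}\,\E\left[\frac{\beta\,\Pi(\alpha)}{\alpha B'(\alpha)}\bigg|_{\alpha=B^{-1}(\beta)}\right]d\beta .
\]
So~\eqref{eq:overlap} holds for almost every $\beta$. Now
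$\tanh'\geq\cosh^{-2}\theta_1$ on $[0,\theta_1]$, whence
$\alpha B'(\alpha)\geq\beta\cosh^{-2}\theta_1$. The bracket
in~\eqref{eq:overlap} is thus at most
$\cosh\theta_1/\cosh\theta_2\leq e^{\theta_1-\theta_2}\leq e^\beta$. By
bounded convergence both sides are continuous in $\beta$, which proves
Theorem~\ref{thm:overlap}.

As $t\to\infty$ we have
$\sum_{j\geq2}\sinh\theta_j/\sinh\theta_1=\sum_{j\geq2}r_j/r_1\to0$
almost surely. Together with $\theta_1-\theta_2\leq\beta$, this forces
$\theta_1$ to stay bounded. Hence $\sum_{j\geq2}\theta_j\to0$ and
$\theta_1\to\beta$, and the bracket tends to $\beta/\sinh\beta$. The
corollary follows from bounded convergence and Euler's product for
$\sinh$. \qed

\paragraph{Proof of Proposition~\ref{prop:holes}.}
We first replace $\Prob_q$ by $\Prob_1$. Remove one box from each odd
column of $\lambda$, and call the result $\bar\lambda$. It is the only
partition with even columns from which $\lambda$ differs by a
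horizontal strip. By the Pieri rule, the law of $\bar\lambda$ under
$\Prob_c$ is proportional to $s_{\bar\lambda}(x)$ for every $c$. Since
$y_j=N+j-1-\lambda'_j$, the two measures can be coupled so that each
$y_j$ changes by at most $1$. We work with $\Prob_1$ from now on.

\emph{Wick's lemma.} Let $d_l:=(\sigma_l-\sigma_{l+1})/2$. It equals
$(-1)^{j-1}$ if $l=y_j$, and $0$ if $l$ is a particle. Its correlations
are found by letting the number of particles vary.
Write~\eqref{eq:little} with $c=1$ in the $N+n$ variables
$x_1,\ldots,x_N,-z_n,\ldots,-z_1$, and expand the determinants along
their last $n$ rows. An extra particle at a hole $l$ of $A$ comes with
the sign $(-1)^{\#\{k\in A:k<l\}}=(-1)^l\sigma_l$. Dividing by the
$N$-variable sum, we get for $|z_i|<1$
\begin{equation} \label{eq:wick}
  \sum_{l_1<\cdots<l_n}\E_1[d_{l_1}\cdots d_{l_n}]\det(z_i^{l_j})
  =\prod_{i=1}^n\frac{g(z_i)}{1+z_i}\prod_{i<j}\frac{z_i-z_j}{1-z_iz_j}=:\Psi_n(z).
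\end{equation}
Let $0=k_0<k_1<\cdots<k_n$. By telescoping,
$\prod_i\sum_{k_{i-1}\leq l<k_i}d_l$ is $(-1)^{\binom n2}$ times the
indicator that $\sigma_{k_i}=(-1)^i$ for all $i$. The coefficients of
$\Psi_n$ are antisymmetric, so summing them over
$k_{i-1}\leq l_i<k_i$ or over $0\leq l_i<k_i$ gives the same result.
Therefore
\begin{equation} \label{eq:odd}
  \Prob_1\left(\sigma_{k_i}=(-1)^i\text{ for all }i\right)
  =\oint\!\cdots\!\oint\prod_{i<j}\frac{z_j-z_i}{1-z_iz_j}
  \prod_{i=1}^n\frac{g(z_i)\,z_i^{-k_i}\,dz_i}{2\pi\im\,(1-z_i^2)},
\end{equation}
the contours being circles around $0$ of radius less than $1$.

\emph{Parities.} Fix $\kappa>0$ and let $z=\varrho e^{\im\phi}$ with
$\varrho=\exp(-2\kappa T^{-1/3})$ and $|\phi|\leq\pi$. Then
$\Re\frac{1-z}{1+z}=\omega\tanh(\kappa T^{-1/3})$, where
$\omega:=(1+\varrho)^2/|1+z|^2\geq1+c\phi^2$. As
$T\tanh(\kappa T^{-1/3})=\kappa T^{2/3}+O(1)$, we obtain
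\begin{equation} \label{eq:gauss}
  \frac{|g(z)|}{|1+z|}\leq C_\kappa\,\varrho^{T/2}\exp\left(-c_\kappa T^{2/3}\phi^2\right).
\end{equation}
On this circle $|1-z|$ and $|1-zz'|$ are at least $c_\kappa T^{-1/3}$.
Suppose that $(T-2k_i)/T^{1/3}\to u_i$, and substitute
$z_i=\exp(-2T^{-1/3}s_i)$. By dominated convergence, \eqref{eq:odd}
tends to
\begin{equation} \label{eq:airy}
  \int_{(\kappa+\im\R)^n}\prod_{i<j}\frac{s_i-s_j}{s_i+s_j}
  \prod_{i=1}^n\frac{e^{s_i^3/3-u_is_i}\,ds_i}{4\pi\im\,s_i}.
\end{equation}
By Appendix~\ref{sec:wishart}, for $u_1>\cdots>u_n$ outside a countable
set, this is the probability that $\#\{j:\ai_j>u_i\}\equiv i\pmod2$ for
all $i$. These probabilities, taken for all subsequences of
$(u_1,\ldots,u_n)$, determine the joint law of the $n$ parities. Indeed,
the indicator attached to a subsequence is a multilinear polynomial in
the spins whose top monomial is the product over that subsequence.

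\emph{Tightness.} Put $\ai_j^\eps:=(T-2y_j)/T^{1/3}$, so that
$r_j^\eps=\exp(t^{1/3}\ai_j^\eps/2)$. The indicator that $l$ is a hole
is $\sigma_ld_l=d_l-2\sum_{l'<l}d_{l'}d_l$. Hence
\[
  \E_1\sum_j\varrho^{2y_j}=\Psi_1(\varrho^2)
  -2\oint_{|z|=\varrho}\Psi_2(z,\varrho^2/z)\frac{dz}{2\pi\im\,(1-z)} .
\]
Here $\varrho^2/z=\bar z$ and $|z-\bar z|\leq2|1-z|$.
By~\eqref{eq:gauss} the right-hand side is $O(\varrho^T)$, that is
\begin{equation} \label{eq:expmom}
  \E_1\sum_je^{2\kappa\ai_j^\eps}\leq C_\kappa\qquad\text{for every }\kappa>0 .
\end{equation}
So the point processes $\{\ai_j^\eps\}$ are tight, and no point escapes
to $+\infty$.

\emph{No double points.} Let $I$ be a subinterval of a fixed compact
set, and let $\#I$ be the number of $\ai_j^\eps$ in $I$. With sums over
the corresponding sites we have
\[
  2\cdot\mathbf 1_{\#I\geq2}\leq\#I-\Big(\sum_ld_l\Big)^2=-2\sum_{l'<l}d_{l'}d_l .
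\]
Cauchy's formula and~\eqref{eq:gauss} give
$|\E_1d_{l'}d_l|\leq CT^{-2/3}$ for these sites. Hence
$\limsup\Prob_1(\#I\geq2)\leq C|I|^2$, and every subsequential limit is
a simple point process.

A simple configuration with finitely many points in each half-line
$(u,\infty)$ is determined by the parities of their numbers, for $u$ in
a countable dense set. So the limit is the GOE Airy process, and
$(r_1^\eps,\ldots,r_J^\eps)$ converges in law for each $J$. Finally
$\sum_{j>J}(r_j^\eps)^2\leq J^{-1}(\sum_jr_j^\eps)^2$ by monotonicity,
and $\sum_jr_j^\eps$ is tight by~\eqref{eq:expmom}. This gives the
convergence in $\ell^2$. \qed

\paragraph{Proof of Proposition~\ref{prop:W}.}
\emph{Removing the hole matrices.} Let $k_*$ be a site with an even
number of particles below it, and put $a:=a_{k_*}$. Let
$l_0<l_1<\cdots$ be the particles in $[k_*,\infty)$; their number is
even. Among the holes in $[k_*,l_i)$, let $n_i$ (resp.\ $n_i'$) count
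those with an even (resp.\ odd) number of particles below them. Set
\[
  X_i:=aq^{i+2n_i'},\qquad Y_i:=aq^{i+2n_i},
\]
and $X_i=Y_i=0$ beyond the last particle. Then $X_i,Y_i\leq aq^i$,
$X_{i+1}\leq qX_i$, $Y_{i+1}\leq qY_i$ and $X_iY_i=a_{l_i}^2$.

As we multiply the $V_k$ for $k\geq k_*$, we factor out of the current
vector the matrix $\diag(1,q^{n-n'})$ or $\diag(q^{n-n'},1)$, according
to whether an even or odd number of particles has been passed. Here
$n,n'$ are the current hole counts. This absorbs all the hole matrices
and does not change the final first coordinate. The matrix of particle
$l_i$ becomes
\[
  \begin{pmatrix}\tilde X_i&1\\1&-\tilde Y_i\end{pmatrix}\quad(i\text{ even}),\qquad
  \begin{pmatrix}\tilde Y_i&1\\1&-\tilde X_i\end{pmatrix}\quad(i\text{ odd}),
\]
where $qbX_i\leq\tilde X_i\leq X_i$ and $qbY_i\leq\tilde Y_i\leq Y_i$.
For even $i$, the particles $l_i$ and $l_{i+1}$ together contribute
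\[
  U_i=\begin{pmatrix}1+\tilde X_i\tilde Y_{i+1}&\tilde Y_{i+1}-\tilde Y_i\\
    \tilde X_i-\tilde X_{i+1}&1+\tilde X_{i+1}\tilde Y_i\end{pmatrix}.
\]
The diagonal entries lie in $[1,1+a^2q^{2i+1}]$. For the other entries
we have
\begin{equation} \label{eq:offd}
  |\tilde X_i-\tilde X_{i+1}|\leq X_i-X_{i+1}+(1-qb)aq^i,
\end{equation}
and likewise for $Y$.

\emph{The uniform bound.} Take $k_*=0$, so $a=\zeta$. We have
$1+a^2q^{2i+1}\geq q(1+a^2q^{2i})\geq q(1+X_i^2)$. The off-diagonal
entries of $U_i/(1+a^2q^{2i+1})$, summed in modulus over $i$, are
therefore at most
\[
  \frac2q\left(\int_0^\infty\frac{dX}{1+X^2}+(1-qb)\sum_{i\geq0}\frac{aq^i}{1+a^2q^{2i}}\right)\leq C .
\]
Hence $|W|\leq C|v_0|\prod_{j\geq0}(1+\zeta^2q^{4j+1})$. From the
definition of $f$, $v_0=(\Phi(0),0)+O(1/\zeta)$. Also
$\Phi(0)\leq(q^4;q^4)_\infty$, and $1/\zeta=O(e^{-t/(2\eps^2)})$ is
negligible compared to $(q^4;q^4)_\infty\geq e^{-C/\eps}$.
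By~\eqref{eq:Theta} we get $|W|\leq C\Theta$.

\emph{The tail of the product.} Now let $k_*$ be such that $a\leq1$.
Since $X_iY_i=a_{l_i}^2$, we have
$\sum_i(a^2q^{2i}-X_iY_i)=\sum_{y_j\geq k_*}a_{y_j}^2$. Both
$X_iY_{i+1}$ and $X_{i+1}Y_i$ are at least $X_{i+1}Y_{i+1}/q$. With
\eqref{eq:offd} and $1-qb=O(\eps)$, this gives
\begin{equation} \label{eq:tail}
  \sum_{i\text{ even}}\left\|\frac{U_i}{1+a^2q^{2i+1}}-\mathrm{Id}\right\|
  \leq C\Big(a+\sum_{y_j\geq k_*}a_{y_j}^2\Big).
\end{equation}
The same bound, with no holes, applies to the infinite product of the
$V_+(a_k)$, $k\geq k_*$. That product maps $v_{k_*}$ to a vector with
first coordinate $\lim_nf(k_*+2n)=\sum_{H\equiv k_*}\varpi(H)$. This
sum is $\Theta(1+o(1))$ for either parity of $k_*$, because $\varpi$ is
a Gaussian weight of variance $1/\eps$.

\emph{The edge window.} Fix $a^+>\alpha r_1$ and a small $a^->0$
different from all the $\alpha r_j$. Choose sites $k^*<k_*$ with
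$a_{k^*}\to a^+$ and $a_{k_*}\to a^-$, and with an even number of
particles below $k_*$. For small $\eps$ there is no hole below $k^*$,
so the vector entering the window $[k^*,k_*)$ is $v_{k^*}$. The window
has $O(1/\eps)$ sites and a bounded number of holes.

In the window, the ratio $R_k:=f(k+1)/f(k)$ satisfies
$R_k\geq qR_{k-1}$ and
$R_kR_{k-1}=(1-b)a_kR_{k-1}+1+ba_k^2/q$ by Lemma~\ref{lem:f}. From
$qR_kR_{k-1}\leq R_k^2\leq R_{k+1}R_k/q$ we deduce that
$R_k=\sqrt{1+a_k^2}+O(\eps)$. Thus
\begin{equation} \label{eq:aligned}
  v_k=f(k)\left(\Big(1,\sqrt{1+a_k^2}-a_k\Big)+O(\eps)\right).
\end{equation}
Next, for bounded $a$,
\[
  V_+(a)=\begin{pmatrix}a&1\\1&-a\end{pmatrix}+\eps a\diag(0,1+\mu)+O(\eps^2),\qquad
  V_-(a)=V_+(a)-\eps\mu a\,\mathrm{Id}+O(\eps^2).
\]
The leading matrix equals $\sqrt{1+a^2}\,\Gamma(a)J\Gamma(a)^{-1}$,
where $J=\diag(1,-1)$ and $\Gamma(a)$ is the rotation whose first
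column is a positive multiple of $(1,\sqrt{1+a^2}-a)$. Therefore
\[
  \Gamma(a_{k+1})^{-1}V_\pm(a_k)\Gamma(a_k)=\sqrt{1+a_k^2}\left(J+\eps K^\pm(a_k)+O(\eps^2)\right),
  \qquad K^-(a)=K^+(a)-\frac{\mu a}{\sqrt{1+a^2}}\,\mathrm{Id},
\]
for smooth matrix functions $K^\pm$. Note that
$(J+\eps K)^2=\mathrm{Id}+2\eps\diag(K_{11},-K_{22})+O(\eps^2)$ is
diagonal to first order. Over a run of consecutive particles, the
product of the factors $J+\eps K^\pm+O(\eps^2)$ is thus a bounded
diagonal matrix with first entry $\exp(\eps\sum_kK^\pm_{11}(a_k))$, up
to $O(\eps)$. Each hole contributes $\mathrm{Id}+O(\eps)$.
By~\eqref{eq:aligned}, the incoming vector lies along the first axis up
to a relative error $O(\eps)$.

Comparing with the product without holes, which maps $v_{k^*}$ to
$v_{k_*}$, we find that
$V_{k_*-1}\cdots V_0v_0=Fv_{k_*}+o(|v_{k_*}|)$, where
\[
  F=\prod_{\alpha r_j>a^-}\frac1{\sqrt{1+\alpha^2r_j^2}}\;
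  \exp\left(-\mu\sum_{j\geq1}\int_{\alpha r_{2j}}^{\alpha r_{2j-1}}
    \frac{\mathbf 1_{a>a^-}\,da}{\sqrt{1+a^2}}\right).
\]
We now apply~\eqref{eq:tail} to both products, and use
$|v_{k_*}|\leq2f(k_*)$. This gives
\[
  \frac W\Theta=F+O\Big(a^-+\sum_{\alpha r_j<a^-}r_j^2\Big)+o(1).
\]
Letting $a^-\to0$ completes the proof. \qed

\section{The weakly asymmetric limit} \label{sec:asep}

This section contains the proof of Proposition~\ref{prop:asep}.

\paragraph{From the six-vertex model to the exclusion process.} Fix
$\eps$, put $\tau:=T/(1-q^2)$, and center the wedge at $0$. Our
dynamics consists of $N-1$ rounds, acting alternately on the even and
odd sites. We may let it act on all of $\Z$, since the added gates meet
no extremum. Each gate has $p(x_ix_j)=(2\tau+o(1))/N$. As $N\to\infty$
the attempted flips become Poisson clocks. So $h$ converges in law to
the state $h_\tau$ of the asymmetric simple exclusion process with
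generator $\sum_jL_j$ and $h_0(j)=|j|$ (compare~\cite{Agg}). This
process makes finitely many jumps before time $\tau$, so the
convergence holds in total variation.

For even $H$, let $\Omega_H(h)$ be the product of the weights $w_1$ of
$h-H$ over all cells $[j,j+2]$ with $j\in2\Z$. The factor $\Phi(N-H)$
in~\eqref{eq:G} accounts for the cells to the left of $-N$. If $h-H$ is
negative at some even site, the product contains the factor
$\delta(1)=0$. Otherwise all its factors lie in $[0,1]$. The same holds
with $w_x$ in place of $w_1$. By bounded convergence,
\begin{equation} \label{eq:Omega}
  \lim_{N\to\infty}G_N/\Theta=\E\,\Omega_H(h_\tau),
\end{equation}
where $H\in2\Z$ has law $\varpi/\Theta$ and is independent of $h_\tau$.
This law is a discrete Gaussian centered at
$(T+1)/2+\eps^{-1}\ln\alpha$, with variance of order $1/\eps$. Hence
$q^{T/2-H}\to\alpha$ in probability: the shift-mixing disappears in the
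limit.

\paragraph{Known estimates.} Let
$Z_\eps(j):=(2\eps)^{-1}q^{h_\tau(j)-T/2}$, linearly interpolated. We
use the narrow wedge version of the theorem of Bertini and
Giacomin~\cite{BG97}, due to~\cite{ACQ}, in the form given
in~\cite[Section~1]{CST} for spin $1/2$. To translate it, note that
$2q\eps^4\tau\to t$ and $(1-q)^2\tau=\eps T/2-t/24+o(1)$.
\begin{itemize}
\item[(Z1)] $Z_\eps(\cdot/\eps^2)$ converges in law, locally uniformly,
  to $e^{t/24}Z(t,\cdot)$. The limit is everywhere positive~\cite{Mue}.
\item[(Z2)] For all $n\geq1$ and $\gamma<1/2$, we have
  $\E Z_\eps(j)^n\leq C_n$ and
  $\E|Z_\eps(j)-Z_\eps(j')|\leq C_\gamma(\eps^2|j-j'|)^\gamma$,
  uniformly in $j,j'\in\Z$.
\item[(Z3)] $u_s(j):=e^{(1-q)^2s}\,\E\,q^{h_s(j)}$ solves
  $\partial_su_s(j)=q\,(u_s(j+1)-2u_s(j)+u_s(j-1))$.
\end{itemize}
The first two statements also hold at time $\tau-K$ when $K\leq1/\eps$.

By (Z3), $\eps^2\sum_je^{\eps^2|j|}\E Z_\eps(j)\leq C$. We combine this
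with $\E Z_\eps^n\leq(\E Z_\eps)^{1/2}(\E Z_\eps^{2n-1})^{1/2}$ and the
Cauchy--Schwarz inequality to get, for all $R\geq0$ and $n\geq1$,
\begin{equation} \label{eq:spacetail}
  \eps^2\sum_{|j|\geq R/\eps^2}\E Z_\eps(j)^n\leq C_ne^{-R/2}.
\end{equation}

\paragraph{Local equilibrium.} Let $\eta_j$ be the indicator that the
step of $h_\tau$ from $j$ to $j+1$ is $\dn$.

\begin{lem} \label{lem:loceq}
  Let $I$ be a bounded interval. The averages of $\eta_j$, $\eta_{j+1}$
  and $\eta_j\eta_{j+1}$ over the even $j\in\eps^{-2}I$ converge in
  probability to $1/2$, $1/2$ and $1/4$.
\end{lem}

\begin{proof}
  Let $\ell=\lceil\eps^{-1/10}\rceil$, $K=\ell^3$ and $h'=h_{\tau-K}$.
  With $\gamma=0.49$ we have $(\eps^2\ell)^\gamma=o(\eps\ell)$. By (Z2)
  and the positivity in (Z1), the average of $|h'(j+\ell)-h'(j)|/\ell$
  over $j\in\eps^{-2}I'$ tends to $0$ in probability, for any bounded
  interval $I'$.

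  We condition on $h'$. The dynamics of the steps consists of stirring
  at rate $q^2$ on each bond, and of one-directional exchanges at rate
  $1-q^2$. Let $\tilde\eta$ be the result of the stirring alone during
  $[\tau-K,\tau]$. Following the stirring backwards from $j$ shows that
  $\Prob(\eta_j\neq\tilde\eta_j)=O(\eps K)\to0$. So it is enough to
  treat $\tilde\eta$. Outside an event of probability $o(1)$,
  $\tilde\eta_j$ is determined by the clocks within distance $K$ of
  $j$. The conditional variances of the three averages therefore tend
  to $0$.

  It remains to compute conditional means. The mean $m_s(j)$ after
  stirring for a time $s$ is the initial configuration convolved with a
  discrete heat kernel. At time $K$, averaging this kernel over $\ell$
  consecutive shifts changes it by $O(\ell/\sqrt K)$ in $\ell^1$. By the
  first paragraph, the average of $|m_K(j)-1/2|$ tends to $0$ in
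  probability. Finally, the covariance at two distinct sites solves the
  two-particle stirring equation with source $-q^2(m_s(j)-m_s(j+1))^2$
  on adjacent pairs. The source is $O((1+s)^{-1})$, and two stirred
  particles are adjacent at time $s$ with probability
  $O((1+s)^{-1/2})$. By Duhamel's formula the covariance at time $K$ is
  $O(K^{-1/2}\ln K)$, which completes the proof.
\end{proof}

\paragraph{End of the proof.} The variable $y$ of~\eqref{eq:w} for the
cell $[j,j+2]$ is $y_j=2\eps\,q^{T/2-H}Z_\eps(j)$.
By~\eqref{eq:spacetail} with $n=4$ and $R=0$, $\max_jy_j\to0$ in
probability. Expanding the logarithms of the weights, we get
\[
  -\ln\Omega_H(h_\tau)=(1+o(1))\sum_{j\in2\Z}\eps^2
  \left(\mu\alpha Z_\eps(j)(\eta_j+\eta_{j+1})+4\alpha^2Z_\eps(j)^2\eta_j\eta_{j+1}\right),
\]
where $o(1)$ tends to $0$ in probability. By~\eqref{eq:spacetail} we
may restrict the sum to $|j|\leq R/\eps^2$ and let $R\to\infty$
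afterwards. In this range $Z_\eps(\cdot/\eps^2)$ is tight in the space
of continuous functions, so Lemma~\ref{lem:loceq} lets us replace
$\eta_j+\eta_{j+1}$ by $1$ and $\eta_j\eta_{j+1}$ by $1/4$. The cells
have length $2\eps^2$ on the macroscopic scale. By (Z1) the sum
converges in law to $\frac{\mu\alpha}2\cM_t+\frac{\alpha^2}2\cQ_t$.
Since $0\leq\Omega_H\leq1$, Proposition~\ref{prop:asep} follows
from~\eqref{eq:Omega}. \qed

\section{Conclusion} \label{sec:conclusion}

Formula~\eqref{eq:overlap} describes the whole crossover from the
diffusive to the localized regime with a single point process, time
entering only as a temperature. Since the integrand is bounded and
explicit, it should give access to corrections to
Corollary~\ref{cor:limit}. We expect the first one to be of order
$t^{-2/3}$ and to come from configurations in which $\ai_1-\ai_2$ is
at most of order $t^{-1/3}$, but we have not proved this.

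Our method covers the first two powers of $Z$ and, as it stands, no
others. In Appendix~\ref{sec:refl} the coefficient of $y^2$ in $\delta$
drops out of the reflection equation, which is why it can be chosen
freely. A term $y^n$ with $n\geq3$ does not drop out. The location of
the endpoint is also out of reach, because marking a cell destroys the
symmetry in the $x_i$.

\appendix

\section{The reflection equation} \label{sec:refl}

We verify~\eqref{eq:refl}. Put $\nu=qx/(1+qx)$ and $\bar\nu=1-\nu$, and
define $\nu',\bar\nu'$ in the same way from $x'$. Put also $p=p(xx')$,
$\gamma=p(x'/x)=\frac{x-x'}{x-q^2x'}$ and $\chi=1-\nu-\nu'$. With
$D=(1+qx)(1+qx')$ we have $p\chi=(1-xx')/D$ and $\nu-\nu'=q(x-x')/D$.
It follows that
\begin{equation} \label{eq:key}
  \gamma\,(\nu-q^2\bar\nu+q^2p\chi)=\nu-\nu' .
\end{equation}
The gates preserve the initial height $m$ and the number of steps
$\up$. Let $y=q^m$ and $Y=(1-b)y$. For the two monotone paths there is
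nothing to prove.

\paragraph{One step up.} Index the paths by the position of this step.
Then $w_x\otimes w_{x'}=\delta(y)(1-Yu)$ with
$u=(q^2\bar\nu,\nu,\bar\nu',\nu'/q^2)$. Gates preserve constants, and
by~\eqref{eq:key} both sides of~\eqref{eq:refl} have the same form with
\[
  u=(q^2\bar\nu',\ \nu'+q^2p\chi,\ \bar\nu'-p\chi,\ \nu'/q^2).
\]

\paragraph{One step down.} Similarly $w_x\otimes w_{x'}=1-Yu$ with
$u=(\nu,q^2\bar\nu,q^2\nu',q^4\bar\nu')$. By~\eqref{eq:key} both sides
have this form with
\[
  u=(\nu',\ q^2(\bar\nu'-p\chi),\ q^2(\nu'+q^2p\chi),\ q^4\bar\nu').
\]

\paragraph{Two steps of each kind.} Let $w_\vee=1-\nu Y$ and
$w_\wedge=1-q^2\bar\nu Y$ be the weights of $\dn\up$ and $\up\dn$, with
primes for $x'$. On $\up\up\dn\dn$ and $\dn\dn\up\up$ the gates
$P_1,P_3$ do nothing, and $F:=P_2(xx')(w_x\otimes w_{x'})$ is symmetric
in $x,x'$. On the four other paths, $F$ is the matrix
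\[
  F_{\wedge\wedge}=(1-p)w_\wedge w'_\wedge+p\,\delta(q^2y),\quad
  F_{\wedge\vee}=w_\wedge w'_\vee,\quad F_{\vee\wedge}=w_\vee w'_\wedge,\quad
  F_{\vee\vee}=(1-q^2p)w_\vee w'_\vee+q^2p\,\delta(y).
\]
Exchanging $x$ and $x'$ transposes it, and $P_1$ and $P_3$ act in the
same way on its first and second index. So~\eqref{eq:refl} says that
$P_1(x'/x)F$ is a symmetric matrix, that is
\[
  F_{\wedge\vee}-F_{\vee\wedge}
  =\gamma\left(F_{\wedge\wedge}-F_{\vee\wedge}+q^2F_{\wedge\vee}-q^2F_{\vee\vee}\right).
\]
The function $\delta$ enters only through $\delta(q^2y)-q^4\delta(y)$,
in which the term $-by^2$ cancels. Expanding, we find that the
left-hand side is $Y(1+q^2-q^2Y)(\nu-\nu')$ and the right-hand side is
$Y(1+q^2-q^2Y)\,\gamma(\nu-q^2\bar\nu+q^2p\chi)$. They agree
by~\eqref{eq:key}. \qed

\section{Parities in the GOE Airy process} \label{sec:wishart}

We identify the integral~\eqref{eq:airy}. Let
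$\xi_1>\cdots>\xi_m>0$ have density proportional to
$\prod_{i<j}(\xi_i-\xi_j)\prod_ie^{-\xi_i}$. The $2\xi_j$ are the
eigenvalues of a real Wishart matrix built from an $m\times(m+1)$
standard Gaussian matrix. By~\cite[Theorem~1]{Sos}
or~\cite[Theorem~1.4]{RRV}, the variables $(\xi_j-2m)/(2m)^{1/3}$,
$j\leq J$, converge jointly in law to $\ai_1,\ldots,\ai_J$ for every
$J$.

This density is the limit $c_i\to1$ of $\det(e^{-c_i\xi_j})/\Lambda(c)$,
where
\[
  \Lambda(c)=\prod_i\frac1{c_i}\prod_{i<j}\frac{c_j-c_i}{c_j+c_i}
\]
by a scaling limit of~\eqref{eq:little}. Let
$\infty=T_0>T_1>\cdots>T_n>0$, and let $\mathcal E$ be the event that
each interval $(T_i,T_{i-1})$ contains an odd number of points. Its
indicator is
\[
  \sum_{j_1<\cdots<j_n}\ \prod_{i=1}^n(-1)^{j_i-i}\,\mathbf 1_{T_i<\xi_{j_i}<T_{i-1}} .
\]
The sign is that of moving the columns $j_1,\ldots,j_n$ of the
determinant to the front. We expand along these columns and integrate;
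the other points are unconstrained and produce a factor $\Lambda$ in
$m-n$ variables. This gives
\[
  \Prob(\mathcal E)=\sum_{k_1,\ldots,k_n\text{ distinct}}\ \prod_{i=1}^ne^{-c_{k_i}T_i}
  \prod_{i<j}\frac{c_{k_j}+c_{k_i}}{c_{k_j}-c_{k_i}}\
  \prod_{i=1}^n\ \prod_{k\notin\{k_1,\ldots,k_n\}}\frac{c_k+c_{k_i}}{c_k-c_{k_i}} .
\]
This is the residue expansion of
\[
  \oint\!\cdots\!\oint\prod_{i<j}\frac{s_i-s_j}{s_i+s_j}
  \prod_{i=1}^n\left(e^{-T_is_i}\prod_{k=1}^m\frac{c_k+s_i}{c_k-s_i}\,\frac{ds_i}{4\pi\im\,s_i}\right),
\]
where the contours lie in the right half-plane and go clockwise around
the $c_k$. Now let $c_k\to1$ and substitute $s=(1-z)/(1+z)$. We obtain
exactly the integral~\eqref{eq:odd}, with $g(z_i)z_i^{-k_i}$ replaced
by $g_{T_i}(z_i)z_i^{-m}$. Take $T_i=2m+u_i(2m)^{1/3}$. The
estimate~\eqref{eq:gauss} applies to each $g_{T_i}$ with $T=2m$, and
the integral converges to~\eqref{eq:airy} as $m\to\infty$.
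Hence~\eqref{eq:airy} is the probability that
$\#\{j:\ai_j>u_i\}\equiv i\pmod2$ for all $i$, whenever no $u_i$ is an
atom of the law of some $\ai_j$. \qed

\end{document}
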